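\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nrd}{nrd}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{Shimura curves and the growth of rank in cocompact lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p,q\geq 2$ and let $n=p+q$ be odd. We show that every lattice in $\SO(p,q)$ is generated by $O(\vol^{200/n})$ elements, where $\vol$ is its covolume and the implied constant depends only on the Lie group. The best general bounds known for cocompact lattices of higher rank saved at most a power of $\log\vol$.

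For spin groups of real rank at least two in any dimension $n\geq5$, we show that the congruence subgroups of level $\nn$ of a given lattice need $O(N\nn^3)$ generators. For odd $n\geq17$, the maximal lattices over a given number field need $O(\log\vol)$ generators. This extends the bound of Lubotzky and Slutsky to infinitely many commensurability classes of cocompact lattices.

These results follow from showing that the fundamental groups of two commuting Shimura curves, together with boundedly many further elements, generate a subgroup of finite index.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a lattice in a simple Lie group. We write $\vol(\Gamma)$ for its covolume with respect to a fixed Haar measure, and $d(\Gamma)$ for its \emph{rank}, the least size of a generating set. Gelander \cite{Gel} proved that $d(\Gamma)=O(\vol(\Gamma))$. Ab\'ert, Gelander and Nikolov \cite{AGN} conjectured that $d(\Gamma)=o(\vol(\Gamma))$ when the real rank is at least two.

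Ab\'ert and Mellick \cite{AM} bounded the rank gradient by the cost of the Poisson point process, and Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} showed that this cost is one in higher rank. Slutsky \cite{Sl} completed the proof of the conjecture by allowing torsion, and made the argument effective. In cocompact congruence towers of real rank $\rho$ he obtains
\[
d(\Gamma)\leq C\vol(\Gamma)\,(\log\vol(\Gamma))^{(1-\rho)/2}(\log\log\vol(\Gamma))^2 .
\]

For non-uniform lattices far more is true: Lubotzky and Slutsky \cite{LS} proved that $d(\Gamma)=O(\log\vol(\Gamma))$. Their proof depends on unipotent elements. As Ab\'ert and Mellick point out, it does not seem to extend to cocompact lattices, while a limiting argument is unlikely to give estimates of this strength. Our first theorem closes most of the gap for odd orthogonal groups of large dimension.

\begin{thm}\label{main}
Let $p,q\geq2$ and let $n=p+q$ be odd. There is a constant $C=C(p,q)$ such that every lattice $\Gamma<\SO(p,q)$ satisfies
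\[
d(\Gamma)\leq C\vol(\Gamma)^{200/n}.
\]
\end{thm}

The lattices here may be cocompact, may have torsion, and may be defined over fields of any degree. To our knowledge this is the first power saving that holds for all lattices in a simple Lie group. The real rank can be as small as two. We have not optimised the number $200$, and the theorem improves on Gelander's only when $n>200$. In congruence towers we get a better exponent, which gives a power saving in every dimension.

Let $F$ be a totally real number field with ring of integers $O$ and a distinguished real place $w$. Call a nondegenerate quadratic space $V$ over $F$ \emph{admissible} if it is definite at all real places other than $w$. If its signature at $w$ is $(p,q)$, its \emph{real rank} is $\min(p,q)$. For an $O$-lattice $L\subset V$ and a nonzero ideal $\nn$, let $\Gamma(\nn)<\Spin(V)$ consist of the elements that preserve $L$ and act trivially on $L/\nn L$. When $V$ is indefinite this is a lattice in $\Spin(p,q)$, and it is cocompact if $F\neq\mathbb{Q}$.

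\begin{thm}\label{level}
Let $V$ be admissible of dimension $n\geq5$ and real rank at least two. There is a constant $C=C(L)$ such that every group $\Gamma(\nn)\leq\Gamma\leq\Gamma(O)$ satisfies $d(\Gamma)\leq C\,N\nn^3$.
\end{thm}

The index of $\Gamma(\nn)$ is $N\nn^{n(n-1)/2+o(1)}$. So the rank of a principal congruence subgroup is at most its covolume to the power $6/(n(n-1))+o(1)$.

For maximal lattices we reach the logarithmic bound. When $n$ is odd, each lattice in Theorem \ref{main} comes from an admissible space, and we say that it is \emph{defined over} the corresponding field $F$.

\begin{thm}\label{maximal}
Let $p,q\geq2$ and let $n=p+q\geq17$ be odd. For every totally real field $F$ there is a constant $C=C(p,q,F)$ such that every maximal lattice $\Gamma<\SO(p,q)$ defined over $F$ satisfies $d(\Gamma)\leq C\log(2+\vol(\Gamma))$.
\end{thm}

For each $F\neq\mathbb{Q}$ this covers infinitely many commensurability classes, all of them cocompact.

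Our proofs are arithmetic rather than stochastic. The main step says that the subgroup attached to a hyperplane cannot be enlarged without reaching finite index.

\begin{thm}\label{hyperplane}
Let $V$ be admissible, let $U\subset V$ be a nondegenerate hyperplane of real rank at least two, and let $\Gamma$ be a congruence subgroup of $\Spin(V)$. If a subgroup $H\leq\Gamma$ contains a congruence subgroup of $\Spin(U)$, then either $H$ preserves $U$ or $H$ has finite index in $\Gamma$.
\end{thm}

In real rank one the corresponding statement is false, by the Klein combination theorem. Criteria of this kind were known for lattices with unipotent elements, see Venkataramana \cite{Ven} and Chatterji and Venkataramana \cite{CV}. We prove Theorem \ref{hyperplane} by moving a vector with the stabilisers of two other vectors in turn. This device is due to Kneser \cite{Kn}, who used it for the congruence subgroup problem, and Erovenko and Rapinchuk \cite{ER} later used it for bounded generation. Here we have to carry it out for two vectors that need not be orthogonal, and in dimension as low as five.

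Iterating gives the following inequality. We write $d(K)$ for the number of topological generators of a profinite group $K$.

\begin{thm}\label{rankinequality}
Let $V$ be admissible of dimension $n\geq5$, and let $U\subset V$ be a nondegenerate subspace of real rank at least two. Let $\Gamma$ be a congruence subgroup of $\Spin(V)$ with closure $K$ in the finite adelic group, and let $\Delta\leq\Gamma$ be a congruence subgroup of $\Spin(U)$. Then
\[
d(\Gamma)\leq d(\Delta)+d(K)+n .
\]
\end{thm}

The passage from a subgroup of finite index to the whole lattice through $K$ follows \cite{LS}. The subgroup $\Delta$ takes over the role that unipotent elements play there and in the work of Sharma and Venkataramana \cite{SV}.

We apply the inequality when $U$ is the norm form of a quaternion algebra. Then $\Delta$ can be taken to be a product of two Fuchsian groups, and its rank is bounded by the area of two Shimura curves. To prove Theorem \ref{main} we show that every lattice contains such a pair of small area.

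We do not obtain a logarithmic bound for all cocompact lattices. The Shimura curves of level $\nn$ have area of order about $N\nn^3$, so this choice of $U$ cannot give one.

\begin{question}
Let $U$ be admissible of real rank at least two, with $F\neq\mathbb{Q}$. Can $\Spin(U)$ have arbitrarily deep congruence subgroups of bounded rank?
\end{question}

By Theorem \ref{rankinequality}, a positive answer for one $U$ passes to every admissible space containing it, up to the term $d(K)$.

\medskip
The paper is organised as follows. Section 2 fixes notation for spin groups. Section 3 proves Theorem \ref{hyperplane}. Section 4 deduces Theorems \ref{rankinequality} and \ref{level}. In Section 5 we find small Shimura curves in an arbitrary lattice and prove Theorems \ref{main} and \ref{maximal}. The appendix states the known facts on covolumes and parahoric subgroups that we quote.

\section{Spin groups and their orbits}

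Throughout, $V$ is an admissible space of dimension $n$ with form $Q(x)=\ip{x,x}$, and $G=\Spin(V)$. The words \emph{signature} and \emph{indefinite} refer to the place $w$. We write $\nu$ for the degree of $F$, $D$ for its discriminant, $\Af$ for its finite adeles, and $F_c$ for the product of its real completions other than $F_w$. A finite place $v$ has prime ideal $\pp$ and norm $Nv$, and it is \emph{odd} if $v\nmid2$.

For a nondegenerate subspace $U$ put $G_U=\Spin(U)\leq G$. The stabiliser of an anisotropic vector $a$ is $G^a=G_{a^\perp}$. A \emph{congruence subgroup} of $G_U$ is the intersection of $G_U(F)$ with a compact open subgroup of $G_U(\Af)$. If $M$ is a local lattice, $\Spin(M)$ denotes its stabiliser in the spin group. A \emph{hyperbolic plane} is the lattice $O_v^2$ with the form $xy$.

We use the following classical facts, together with Witt's theorem and the Hasse--Minkowski theorem.

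\begin{itemize}
\item[(F1)] \emph{Strong approximation} \cite[Theorem 7.12]{PlR}. If $U$ is indefinite and $\dim U\geq3$, then $G_U(F)$ is dense in $G_U(\Af)\times G_U(F_c)$. In particular, congruence subgroups of $G_U$ are Zariski dense.

\item[(F2)] \emph{Spinor norms} \cite[91:6 and 101:8]{OM}. Over $F$ and its completions, the image of $G_U$ in $\SO(U)$ is the kernel of the spinor norm $\theta$. If $\dim U\geq3$, then $\theta$ is onto at every finite place. Over $F$, its image then consists of the square classes that are positive at every real place where $U$ is definite.

\item[(F3)] \emph{The congruence subgroup property.} If $\dim U\geq5$ and $U$ has real rank at least two, then every subgroup of finite index in a congruence subgroup of $G_U$ is a congruence subgroup. Centrality of the congruence kernel is due to Kneser, Rapinchuk and Tomanov, see \cite{Kn,PR10}. The kernel is then trivial by \cite{PR96}, because $G_U(F_w)$ is not topologically simply connected.

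\item[(F4)] \emph{Unimodular lattices} \cite[\S92]{OM}, \cite[\S4]{Kn2}. Let $M$ be unimodular at an odd place. If $\dim M\geq2j+1$, then $M$ has $j$ orthogonal hyperbolic planes as summands. If $\dim M\geq2$, then $\theta(\SO(M))$ is the group of unit square classes. Every isometry between primitive sublattices of $M$ extends to $M$.
\end{itemize}

\begin{lem}\label{localorbit}
Let $M$ be unimodular at an odd place. If $\dim M\geq3$, then $M$ contains primitive vectors of every integral norm. If $\dim M\geq4$, then $\Spin(M)$ is transitive on the primitive vectors of each norm.
\end{lem}

\begin{proof}
The first claim already holds in a hyperbolic plane. For the second, the orthogonal group of $M$ is transitive by (F4). A primitive vector lies in a unimodular summand of dimension at most two. The complement has dimension at least two, so its isometries can be used to correct the determinant and the spinor norm.
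\end{proof}

The next lemma turns adelic orbits into orbits of congruence subgroups.

\begin{lem}\label{globalorbit}
Let $a\in V$ be anisotropic and let $K^a<G^a(\Af)$ be compact and open. Suppose that $a$ and $y\in V$ span a nondegenerate plane whose orthogonal complement $W$ is indefinite of dimension at least three. Then every $y'\in V\cap K^ay$ lies in $(G^a(F)\cap K^a)y$.
\end{lem}

\begin{proof}
Witt's theorem gives an element of $\SO(a^\perp)(F)$ taking $y$ to $y'$. Its spinor norm is positive at the real places other than $w$, so by (F2) it can be corrected by an element of $\SO(W)(F)$. Thus $gy=y'$ for some $g\in G^a(F)$.

Choose $k\in K^a$ with $ky=y'$. Then $g^{-1}k\in G_W(\Af)$. By (F1) there is $h\in G_W(F)\cap g^{-1}kK^a$. The element $gh$ lies in $G^a(F)\cap K^a$ and takes $y$ to $y'$.
\end{proof}

\section{Hyperplane subgroups are almost maximal}

In this section we prove Theorem \ref{hyperplane}. Write $U=a^\perp$ and scale the form so that $Q(a)=1$. Then $V$ is positive definite away from $w$ and has signature $(p,q)$ with $p\geq3$ and $q\geq2$. Hence:
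\begin{equation}\label{complement}
\begin{gathered}
\text{the complement of a nondegenerate plane containing a vector of norm one}\\
\text{is indefinite and has dimension at least three.}
\end{gathered}
\end{equation}
This is where higher rank is used.

We assume that $H$ does not preserve the line $Fa$. After enlarging $\Gamma$ we may assume that $\Gamma=G(F)\cap K$ with $K=\prod_vK_v$.

The idea is as follows. The group $H$ contains congruence subgroups of both $G^a$ and $G^b$, for a translate $b$ of $a$. Given $x\in\Gamma a$, we look for a vector $x'$ with $\ip{x',a}=\ip{x,a}$ and $\ip{x',b}=\ip{a,b}$. If $x'$ satisfies the right congruences, then $G^a$ moves $x$ to $x'$ and $G^b$ moves $x'$ to $a$, both inside $H$. We carry this out for all $x$ in a nonempty adelic open set, which is enough by compactness.

\subsection{A second vector and an open set}

Let $b_0$ be any vector of norm one outside $Fa$, and let $z\neq0$ be the projection of $a$ to $b_0^\perp$. The connected group $G^{b_0}$ acts irreducibly on $b_0^\perp$, so the vectors $gz-z$ span $b_0^\perp$. Therefore
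\begin{equation}\label{nonconstant}
g\mapsto\ip{ga,a}\quad\text{is not constant on }G^{b_0}.
\end{equation}
Take $b_0\in Ha\setminus Fa$. Then $H$ contains a congruence subgroup of $G^{b_0}$, which is Zariski dense. By \eqref{nonconstant} there is $b\in Ha$ with
\[
\beta:=\ip{a,b}\neq\pm1 .
\]
So $a$ and $b$ span a nondegenerate plane $P$.

Choose compact open subgroups $K^a=\prod_vK^a_v$ of $G^a(\Af)$ and $K^b=\prod_vK^b_v$ of $G^b(\Af)$, contained in $K$, such that $H$ contains
\[
H^a=G^a(F)\cap K^a\qquad\text{and}\qquad H^b=G^b(F)\cap K^b .
\]
At the real places $v\neq w$ put $K^a_v=G^a(F_v)$ and $K^b_v=G^b(F_v)$.

Fix a lattice $L\subset V$. Let $S$ be a finite set of finite places, containing those above $2$, such that for finite $v\notin S$:
\begin{itemize}
\item $L_v$ is unimodular and contains $a$ and $b$, and $1-\beta^2$ is a unit;
\item $K_v=\Spin(L_v)$, $K^a_v=\Spin(L_v\cap a^\perp)$ and $K^b_v=\Spin(L_v\cap b^\perp)$.
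\end{itemize}
Fix one finite place $v_1\notin S$.

The level sets of $\ip{\cdot,a}$ on the unit sphere, for values other than $\pm1$, are $G^a$-orbits over the algebraic closure. By \eqref{nonconstant} applied to $b$, the map $(g,h)\mapsto gha$ from $G^a\times G^b$ to the sphere is dominant. It is therefore a submersion on a dense Zariski open set. So for $v\in S$, and for real $v\neq w$, we can choose a nonempty open subset of the unit sphere over $F_v$,
\[
\Omega_v\subseteq K^a_vK^b_va .
\]
We shrink one of these sets so that $\ip{x,b}\neq\pm\beta$ on it. We also put
\[
\Omega_{v_1}=\{x\in L_{v_1}\mid Q(x)=1,\ v_1(1-\ip{x,a})=1\}.
\]
By Lemma \ref{localorbit}, this open set is nonempty and contained in $K_{v_1}a$. Let $\Omega$ be the product of these finitely many sets.

\begin{prop}\label{openorbit}
Every $x\in\Gamma a$ that lies in $\Omega$ belongs to $Ha$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{hyperplane}, given Proposition \ref{openorbit}]
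The set $\mathcal N=\{g\in K\times G(F_c)\mid ga\in\Omega\}$ is nonempty and open in a compact group, in which $\Gamma$ is dense by (F1). Hence finitely many translates $\mathcal N\gamma_i$ with $\gamma_i\in\Gamma$ cover this group. By the proposition, $\Gamma\cap\mathcal N\subseteq H(\Gamma\cap G^a)$. Since $H^a$ has finite index in $\Gamma\cap G^a$, it follows that $\Gamma$ is a finite union of right cosets of $H$.
\end{proof}

\subsection{Proof of Proposition \ref{openorbit}}

\emph{Step 1. We may assume that the projection of $x$ to $a^\perp$ is primitive at every finite $v\notin S$.}

At $v_1$ this already holds, because the projection has norm $1-\ip{x,a}^2$, which has valuation one. At another $v\notin S$, the projection fails to be primitive exactly when $x\equiv\pm a$ modulo $\pp$.

We will replace $x$ by $\delta x$ with $\delta\in H^b$, which leaves $\ip{x,b}$ unchanged. The congruence $\delta x\equiv\pm a$ forces $\ip{x,b}\equiv\pm\beta$. As $\ip{x,b}\neq\pm\beta$, this confines $v$ to a finite set that does not depend on $\delta$.

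At each $v\neq v_1$ in that set there is $\delta_v\in K^b_v$ with $\delta_vx\not\equiv\pm a$. Indeed, if $x\equiv\pm a$, then the projection of $x$ to $b^\perp$ has unit norm, and by Lemma \ref{localorbit} its orbit has more than two elements modulo $\pp$. By (F1) we can choose $\delta\in H^b$ close to these $\delta_v$, and close to the identity at the places defining $\Omega$. Then $\delta x$ lies in $\Omega$ and has the required property.

\medskip
\emph{Step 2. The local solutions.}

Put $\alpha=\ip{x,a}$. Let $x_1\in P$ be the vector with $\ip{x_1,a}=\alpha$ and $\ip{x_1,b}=\beta$. We look for $x'=x_1+u$ with $u\in P^\perp$. The condition $Q(x')=1$ reads $Q(u)=c$, where
\[
c=1-Q(x_1)=\frac{(1-\alpha)(1+\alpha-2\beta^2)}{1-\beta^2}.
\]
Since $v_1(1-\alpha)=1$, we have $\alpha\neq\pm1$ and $v_1(c)=1$. For $v\neq w$ let
\[
\mathcal Y_v=\{u\in P^\perp\otimes F_v\mid x_1+u\in K^a_vx\cap K^b_va\}.
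\]
The orbit $K^a_vx$ is open in $\{y\mid Q(y)=1,\ \ip{y,a}=\alpha\}$, and the orbit $K^b_va$ is open in $\{y\mid Q(y)=1,\ \ip{y,b}=\beta\}$. So $\mathcal Y_v$ is open in the quadric $Q(u)=c$. We check that it is nonempty.

If $v\in S$ or $v$ is real, then $x=gha$ with $g\in K^a_v$ and $h\in K^b_v$. The vector $ha=g^{-1}x$ has the form $x_1+u$, with $u\in\mathcal Y_v$.

If $v\notin S$ is finite, then $L_v$ is the orthogonal sum of its intersections with $P$ and $P^\perp$, and $x_1\in L_v$. By Lemma \ref{localorbit} there are primitive $u\in P^\perp\cap L_v$ of norm $c$. For any such $u$, the projections of $x_1+u$ to $a^\perp$ and $b^\perp$ are primitive. They have the same norms as the projections of $x$ and $a$ respectively, and those are primitive too. By Lemma \ref{localorbit} again, $u\in\mathcal Y_v$. Thus $\mathcal Y_v$ contains \emph{all} primitive vectors of norm $c$.

\medskip
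\emph{Step 3. There is a rational $u$ that lies in $\mathcal Y_v$ for every finite $v$.}

By \eqref{complement} and Step 2, the space $P^\perp$ represents $c$ at every place. So there is a rational $u_0\in P^\perp$ of norm $c$. It lies in $\mathcal Y_v$ for almost all $v$. By Witt's theorem there is $g\in\SO(P^\perp)(\Af)$, trivial at almost all places, such that $g_vu_0\in\mathcal Y_v$ for all finite $v$ and $g_{v_1}u_0$ is a primitive vector of $L_{v_1}$.

We claim that $g$ can be modified, keeping $g_vu_0\in\mathcal Y_v$, so that $\theta(g)=\theta(\varrho)$ for some $\varrho\in\SO(P^\perp)(F)$. Let $W=P^\perp\cap u_0^\perp$. We are free to multiply $g$ on the right by $\SO(W)(\Af)$. If $n\geq6$, then $\dim W\geq3$, and by (F2) we can arrange that $\theta(g)=1$.

Suppose that $n=5$. Then $W$ is a multiple of the norm form of $E=F(\sqrt{-\det W})$. As $v_1(c)=1$, the extension $E/F$ is ramified at $v_1$. The spinor norms of $\SO(W)(\Af)$ are the norms of finite ideles of $E$. We may also multiply $g$ on the left by $\SO(P^\perp\cap L_{v_1})$, which supplies every unit spinor norm at $v_1$.

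By class field theory, $F^\times N(\mathbb A_E^\times)$ has index two in the ideles of $F$ and does not contain $O_{v_1}^\times$. Represent $\theta(g)$ by an idele whose archimedean components are $1$. We can then write
\[
\theta(g)=f\cdot N(e)\cdot s,\qquad f\in F^\times,\quad e\in\mathbb A_E^\times,\quad s\in O_{v_1}^\times .
\]
At each real place other than $w$ the plane $W$ is definite, so $E$ is complex there and $f$ is positive. By (F2), $f=\theta(\varrho)$ for some $\varrho\in\SO(P^\perp)(F)$. The two permitted modifications remove $N(e)$ and $s$, which proves the claim.

Now $g\varrho^{-1}$ lifts to $G_{P^\perp}(\Af)$. So the open set
\[
\{h\in G_{P^\perp}(\Af)\mid h_v\varrho u_0\in\mathcal Y_v\text{ for all finite }v\}
\]
is nonempty. By (F1) it contains a rational element $h$, and we take $u=h\varrho u_0$.

\medskip
\emph{Step 4.} The rational vector $x'=x_1+u$ lies in $K^ax\cap K^ba$. The planes spanned by $a,x$ and by $b,a$ are nondegenerate. By \eqref{complement} and Lemma \ref{globalorbit}, $x'\in H^ax\cap H^ba$. Hence $x\in Ha$. \qed

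\section{Generating a lattice from two Shimura curves}

\subsection{The rank inequality}

\begin{proof}[Proof of Theorem \ref{rankinequality}]
Choose a chain of nondegenerate subspaces $U=U_0\subset U_1\subset\dots\subset U_j=V$, each a hyperplane in the next. By Zariski density there are $\gamma_i\in\Gamma\cap G_{U_i}$ that do not preserve $U_{i-1}$. Put $H_0=\Delta$ and $H_i=\langle H_{i-1},\gamma_i\rangle$.

We claim that $H_i$ is a congruence subgroup of $G_{U_i}$. If this holds for $i-1$, then Theorem \ref{hyperplane}, applied in $U_i$, shows that $H_i$ has finite index in $\Gamma\cap G_{U_i}$. As $\dim U_i\geq5$, the claim follows from (F3).

In particular $H_j$ contains $G(F)\cap K'$ for some open normal subgroup $K'\leq K$. The corresponding quotient of $\Gamma$ is $K/K'$, which needs at most $d(K)$ generators. Their lifts generate $\Gamma$ together with $H_j$.
\end{proof}

The term $d(K)$ is small. Estimates like the next one appear in \cite{LS}.

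\begin{lem}\label{profiniterank}
Let $K<G(\Af)$ be compact and open. Suppose that $K$ contains a hyperspecial subgroup of $G(F_v)$ for every $v$ not lying above a given set $\Sigma$ of rational primes. Then $d(K)\leq C_n\nu^2(1+|\Sigma|)$, where $C_n$ depends only on $n$.
\end{lem}

\begin{proof}
First, every closed subgroup of $\GL_M(\ZZ_\ell)$ has $O(M^2)$ topological generators, uniformly in $\ell$. Indeed, the kernel of reduction modulo $\ell^2$ is uniform of dimension $M^2$, so its closed subgroups need at most $M^2$ generators \cite{DDMS}. The next layer is elementary abelian of rank $M^2$. A subgroup of $\GL_M(\mathbb F_\ell)$ has Sylow $\ell$-subgroups of order at most $\ell^{M^2}$, and its other Sylow subgroups are monomial over the algebraic closure. All of them need $O(M^2)$ generators. By the theorem of Guralnick and Lucchini \cite{Gur,Luc}, the group needs at most one more generator than its Sylow subgroups do.

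Compact subgroups of $\prod_{v\mid\ell}G(F_v)$ embed in $\GL_M(\ZZ_\ell)$ with $M=2^n\nu$. We have $K=K_\Sigma\times\prod_{\ell\notin\Sigma}K_\ell$, where each $K_\ell$ is a product of hyperspecial subgroups. Filtering $K_\Sigma$ one prime at a time gives $d(K_\Sigma)=O(M^2|\Sigma|)$.

As $G$ is simply connected, each $K_\ell$ is generated by two pro-$\ell$ subgroups, namely the preimages of two opposite maximal unipotent subgroups of its reduction. A product of pro-$\ell$ groups for distinct primes needs no more generators than its factors do. So $\prod_{\ell\notin\Sigma}K_\ell$ has $O(M^2)$ generators.
\end{proof}

\subsection{Congruence subgroups of a given lattice}

Suppose that $U$ has dimension four and square determinant. Then $U$ is a multiple of the norm form of a quaternion algebra $B$, and
\[
G_U=\SL_1(B)\times\SL_1(B),\qquad (g,h)\cdot x=gxh^{-1}.
\]
If $U$ has signature $(2,2)$, then $B$ splits at $w$ and at no other real place. For an order $\OO\subset B$, the group $\OO^1$ of norm one elements is then Fuchsian.

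\begin{proof}[Proof of Theorem \ref{level}]
Scale $Q$ so that $V$ is positive definite away from $w$ and $p\geq3$. Take a subspace $V'$ of signature $(3,2)$. Its determinant is totally positive, so it is represented by a vector $a\in V'$. The space $U=V'\cap a^\perp$ has square determinant and signature $(2,2)$. Let $B$ be as above and fix an order $\OO$.

There is an ideal $\nn_0$, independent of $\nn$, such that $\Gamma(\nn)$ contains $\Delta_\nn\times\Delta_\nn$, where $\Delta_\nn$ consists of the elements of $\OO^1$ congruent to $1$ modulo $\nn\nn_0\OO$. The index of $\Delta_\nn$ in the finitely generated group $\OO^1$ is $O(N\nn^3)$. By Schreier's formula $d(\Delta_\nn)=O(N\nn^3)$.

The closure $K$ of $\Gamma$ contains a hyperspecial subgroup at all places that lie outside a fixed finite set and do not divide $\nn$. So $d(K)=O(1+\log N\nn)$ by Lemma \ref{profiniterank}. Now apply Theorem \ref{rankinequality}.
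\end{proof}

\section{Every lattice contains small Shimura curves}

A general lattice is a subgroup of some index $m$ in a maximal one, and its level can be hard to control. We avoid the level altogether. The adelic group contains about $n/16$ commuting copies of a group of bounded dimension, and we show that they cannot all have large orbits on a set of size $m$. Strong approximation then moves a pair of Shimura curves into a copy with small orbits.

\subsection{Small orbits of commuting subgroups}

Let $Y_v$ be the group of $O_v$-points of the split simply connected Chevalley group of type $D_4$. This is the spin group of the sum of four hyperbolic planes. Put $Y=\prod_vY_v$. Polynomial bounds on the representation growth of such groups are well known, see \cite{LL}. We need one that is uniform in $F$.

\begin{lem}\label{zeta}
We have $\sum_\tau(\dim\tau)^{-8}\leq2^\nu$, where $\tau$ runs over the continuous irreducible complex representations of $Y$.
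\end{lem}

\begin{proof}
The sum is a product of local sums. Let $\tau$ be a nontrivial irreducible representation of $Y_v$. The roots are $\pm e_i\pm e_j$, and the root subgroups $x_\chi$ are all conjugate and generate $Y_v$. Let $k\geq1$ be least such that $\tau$ is trivial on the groups $x_\chi(\pp^k)$.

For $y\in\pp^k$, the Gauss decomposition of $x_{-\chi}(1)x_\chi(y)x_{-\chi}(-1)$ shows that $\chi^\vee(1-y)$ lies in the kernel of $\tau$. So the kernel contains the principal congruence subgroup of level $\pp^k$. Hence at most $Nv^{28k}$ representations have a given $k$.

Next restrict $\tau$ to the abelian group generated by the six root subgroups for $e_1\pm e_j$. Some character $\psi$ that occurs is nontrivial on $x_{e_1+e_2}(\pp^{k-1})$. Conjugate $\psi$ by $\prod_\epsilon x_{e_2-\epsilon}(s_\epsilon)$, where $\epsilon$ runs over $\pm e_3,\pm e_4$. This multiplies its value on $x_{e_1+\epsilon}(y)$ by $\psi(x_{e_1+e_2}(\pm s_\epsilon y))$. Distinct choices of the four parameters modulo $\pp^k$ give distinct characters, so $\dim\tau\geq Nv^{4k}$.

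The local sum is therefore at most $\sum_{k\geq0}Nv^{-4k}$, and the product is at most $\zeta_F(4)\leq\zeta(4)^\nu\leq2^\nu$.
\end{proof}

\begin{lem}\label{smallorbit}
Let $J\leq Y^t$ be an open subgroup of index $M$. Then $J$ meets one of the $t$ factors in a subgroup of index at most $2^\nu M^{10/t}$.
\end{lem}

\begin{proof}
Let $s_i$ be the index for the $i$th factor. This factor is normal, so all its orbits on $Y^t/J$ have size $s_i$. Decompose $\CC[Y^t/J]$ into irreducible summands. Pick one summand $\pi_1\otimes\dots\otimes\pi_t$ at random, with probability proportional to its dimension.

In a transitive permutation representation, an irreducible $\tau$ has multiplicity at most $\dim\tau$. Hence the probability that $\pi_i\cong\tau$ is at most $(\dim\tau)^2/s_i$. By Lemma \ref{zeta},
\[
\EE\big[(\dim\pi_i)^{-10}\big]\leq2^\nu/s_i .
\]
Jensen's inequality gives $\log s_i\leq\nu\log2+10\,\EE[\log\dim\pi_i]$. Now sum over $i$ and use $\prod_i\dim\pi_i\leq M$.
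\end{proof}

\begin{lem}\label{fewplaces}
Let $K$ be an open subgroup of index $m$ in a product of profinite groups. Then $K$ contains all but at most $2\log_2m$ of the factors that are perfect.
\end{lem}

\begin{proof}
Take $j$ perfect factors that are not contained in $K$. Each has all its orbits on the cosets of $K$ of size at least two, so its invariants form at most half of the permutation representation. By averaging as above, at least $j/2$ of them act nontrivially on some irreducible summand. Each of these contributes a tensor factor of dimension at least two, so $2^{j/2}\leq m$.
\end{proof}

\subsection{The data attached to a lattice}

Let $n=2r+1\geq17$ and let $\Gamma_0<\SO(p,q)$ be a lattice, with $p,q\geq2$. By (A1) in the appendix, we may assume that $\Gamma_0$ is an arithmetic subgroup of $\SO(V)(F)$ for an admissible space $V$. We scale $V$ to be positive definite away from $w$.

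Let $\Gamma$ be the preimage of $\Gamma_0$ in $G(F)$, and let $\bar\Gamma$ be its image in $\Gamma_0$. By (F3), $\Gamma=G(F)\cap K$ for a compact open subgroup $K$.

Choose $L$ maximal among the $\Gamma_0$-invariant lattices that are contained in their duals. For each prime $\pp$, the lattice $L+(\pp^{-1}L\cap\pp L^\#)$ is also invariant and contained in its dual, so it equals $L$. Therefore, at an odd place, $L_v$ is the orthogonal sum of a unimodular lattice and a unimodular lattice scaled by a uniformiser.

By (A2), the compact group $\SO(L_v)$ normalises a parahoric subgroup $P_v\geq\Spin(L_v)$. For almost all $v$ these two groups are equal and hyperspecial. Define
\[
T=\{v\mid P_v\text{ is not hyperspecial}\},\qquad m=\Big[\prod_vP_v:K\Big].
\]
The group $\Gamma_0$ normalises $\Lambda=G(F)\cap\prod_vP_v$, and $[\Lambda:\Gamma]=m$ by (F1). In particular, \emph{$m=1$ if $\Gamma_0$ is maximal}.

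The following estimate is of the type proved by Borel and Prasad \cite{BP}. Put $\kappa_r=\prod_{i=1}^r(2i-1)!/(2\pi)^{2i}$.

\begin{lem}\label{volume}
We have $[\Gamma_0:\bar\Gamma]\leq2^{|T|+3\nu}D$, and
\[
\vol(\Gamma_0)\geq c\,m\,(\kappa_r/8)^\nu D^{r^2}2^{|T|}
\]
for a constant $c>0$ depending only on $\SO(p,q)$ and its Haar measure.
\end{lem}

\begin{proof}
The spinor norm embeds $\Gamma_0/\bar\Gamma$ in $F^\times/F^{\times2}$. At an odd place $v\notin T$, the group $P_v$ stabilises a lattice that is unimodular for a multiple of $Q$, and this lattice is unique up to scalars. So $\Gamma_0$ preserves it, and by (F4) its spinor norms have even valuation at $v$.

At most $|T|+\nu$ finite places remain. By the $S$-unit theorem, the square classes with even valuation outside these places number at most $2^{|T|+2\nu}h_F$, where $h_F$ is the class number. Every ideal class contains an ideal of norm at most $\sqrt D$, so $h_F\leq\zeta_F(2)D\leq2^\nu D$. This proves the first claim.

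Up to a constant, $\vol(\Gamma_0)=m\vol(\Lambda)/[\Gamma_0:\bar\Gamma]$. The second claim follows from (A3), since $\frac12\dim G-1\geq r^2$ and $e(P_v)\geq4$ for $v\in T$.
\end{proof}

\subsection{Placing the curves}

\begin{prop}\label{mainbound}
Let $t=\lfloor(n-1)/16\rfloor$. There is a constant $C_n$, depending only on $n$, such that
\[
d(\Gamma_0)\leq C_n\Big((2^\nu D)^{165}\,m^{10/t}+\nu^2\big(1+|T|+\log m\big)\Big).
\]
\end{prop}

\begin{proof}
\emph{Commuting copies of $Y$.} Let $Z_v$ be the sum of four hyperbolic planes over $O_v$, so that $Y_v=\Spin(Z_v)$. For each finite place we choose $t$ similitudes $Z_v\otimes F_v\to V_v$ onto mutually orthogonal subspaces, with a common multiplier $\lambda_v$. They induce a homomorphism $\varphi_v\colon Y_v^t\to G(F_v)$.

If $v$ is odd, one of the two components of $L_v$ has dimension at least $(n+1)/2\geq8t+1$. By (F4) we can map the $t$ copies of $Z_v$ onto orthogonal summands of that component. Then $\lambda_v$ is $1$ or a uniformiser, $\lambda_v=1$ for almost all $v$, and $\varphi_v(Y_v^t)\leq P_v$.

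If $v\mid2$, we take $\lambda_v=1$. The embeddings exist because $V_v$ has Witt index at least $(n-3)/2\geq4t$. By (A2) we can compose them with an element of $G(F_v)$ so that a Sylow pro-$2$ subgroup of $Y_v^t$ maps into $P_v$. This subgroup has index at most $Nv^{16t}$.

Since $\prod_{v\mid2}Nv\leq2^\nu$, the preimage of $K$ in $Y^t$ has index at most $2^{16t\nu}m$. Lemma \ref{smallorbit} selects one of the $t$ factors. Write $j_v\colon Z_v\otimes F_v\to V_v$ for its similitudes and $j\colon Y\to G(\Af)$ for the induced homomorphism. Then
\begin{equation}\label{block}
[Y:j^{-1}(K)]\leq2^{161\nu}m^{10/t}.
\end{equation}

\emph{A quaternion algebra inside this copy.} Let $B$ be the quaternion algebra ramified at the real places other than $w$ and, if $\nu$ is even, at one place $v_0\mid2$. Let $\OO\subset B$ be a maximal order. By the Hasse--Minkowski theorem we can identify $(B,\nrd)$ with a subspace $U\subset V$. We now define isometric embeddings $\iota_v\colon U_v\to V_v$.

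For $v\neq v_0$, the lattice $(\OO_v,\nrd)$ is a sum of two hyperbolic planes, which we view as a summand of $Z_v$. Choose $\mu_v\in B_v$ with $\nrd(\mu_v)=\lambda_v^{-1}$, taking $\mu_v=1$ when $\lambda_v=1$. Put
\[
\iota_v(x)=j_v(\mu_vx),\qquad \mathcal R_v=\mu_v^{-1}\OO_v\mu_v .
\]
The homomorphism induced by $\iota_v$ takes $\mathcal R_v^1\times\OO_v^1$ into $j(Y_v)$.

At $v_0$ put $\mathcal R_{v_0}=\OO_{v_0}$, and embed $U_{v_0}$ isometrically in $Z_{v_0}\otimes F_{v_0}$. This is possible because the codimension is at least three. By (A2) we can choose the embedding so that the Sylow pro-$2$ subgroup of $\OO_{v_0}^1\times\OO_{v_0}^1$ maps into $Y_{v_0}$. Its index is $(Nv_0+1)^2\leq2^{4\nu}$. Let $\iota_{v_0}$ be the composition with $j_{v_0}$.

The $\mathcal R_v$ are the completions of a maximal order $\mathcal R$. Let $\iota\colon G_U(\Af)\to G(\Af)$ be the induced homomorphism. By \eqref{block}, the group $\iota^{-1}(K)$ meets $\prod_v(\mathcal R_v^1\times\OO_v^1)$ in a subgroup of index at most
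\[
s=2^{165\nu}m^{10/t}.
\]

\emph{Making the embedding rational.} By Witt's theorem $\iota_v$ extends to an isometry of $V_v$. By (F2) we can correct its determinant and spinor norm on $U^\perp$, so $\iota_v$ is the restriction of some $g_v\in G(F_v)$. For almost all $v$, both $\OO_v$ and $\iota_v(\OO_v)$ are unimodular summands of the unimodular lattice $L_v$. There (F4) lets us take $g_v\in\Spin(L_v)$. Thus $\iota$ is conjugation by an element $g\in G(\Af)$.

By (F1), $g\in K\gamma$ for some $\gamma\in G(F)$. Then
\[
\iota^{-1}(K)=G_U(\Af)\cap\gamma^{-1}K\gamma .
\]
So $\gamma^{-1}\Gamma\gamma$ contains $\Delta_1\times\Delta_2$, where $\Delta_1\leq\mathcal R^1$ and $\Delta_2\leq\OO^1$ are congruence subgroups of index at most $s$. By (A4) and Schreier's formula, $d(\Delta_i)\leq13sD^{3/2}$. Theorem \ref{rankinequality} gives
\[
d(\Gamma)\leq26sD^{3/2}+d(K)+n .
\]

\emph{The remaining terms.} For $v\notin T$ with $v\nmid6$, the group $P_v$ is perfect. By Lemma \ref{fewplaces}, $K$ contains all but $2\log_2m$ of these groups. Lemma \ref{profiniterank} then bounds $d(K)$ by a multiple of $\nu^2(1+|T|+\log m)$. Finally, $d(\Gamma_0)\leq d(\Gamma)+\log_2[\Gamma_0:\bar\Gamma]$, and Lemma \ref{volume} bounds the last term by $|T|+3\nu+\log_2D$.
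\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Covolumes are bounded below by the Kazhdan--Margulis theorem. So for $n<200$ the statement follows from \cite{Gel}.

Let $n>200$, so that $r\geq100$. Stirling's formula gives $\kappa_r\geq8\cdot4^r$. By Lemma \ref{volume},
\[
\vol(\Gamma_0)\geq c\,m\,(2^\nu D)^{n-1}\,2^{|T|}.
\]
Since $n$ is odd, $t\geq(n-15)/16$. Hence both $10/t$ and $165/(n-1)$ are at most $200/n$, and the first term in Proposition \ref{mainbound} is $O(\vol(\Gamma_0)^{200/n})$. Each of $\nu$, $|T|$ and $\log m$ is $O(\log(2+\vol(\Gamma_0)))$, so the second term satisfies the same bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
Here $m=1$, while $\nu$ and $D$ are fixed. Proposition \ref{mainbound} gives $d(\Gamma_0)=O(1+|T|)$, and Lemma \ref{volume} gives $2^{|T|}=O(\vol(\Gamma_0))$.
\end{proof}

\appendix
\section{Covolumes and parahoric subgroups}

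The following facts are known. We state them in the form in which they are used.

\medskip\noindent
\textbf{(A1) Arithmeticity.} Let $p,q\geq2$ with $p+q$ odd. After conjugation, every lattice in $\SO(p,q)$ is a subgroup of $\SO(V)(F)$ commensurable with the stabiliser of a lattice in $V$, for some admissible space $V$. This is the arithmeticity theorem of Margulis \cite{Mar}, combined with two standard facts. The adjoint groups of type $B_r$ are the groups $\SO(V)$, and the commensurator of an arithmetic subgroup of an adjoint group consists of rational points.

\medskip\noindent
\textbf{(A2) Parahoric subgroups} \cite{Tits}. Let $G$ be simple and simply connected over a finite extension $F_v$ of $\mathbb Q_\ell$. Every compact subgroup of the adjoint group fixes a point of the building. The stabiliser of a point in $G(F_v)$ is a parahoric subgroup. Every parahoric subgroup contains an Iwahori subgroup with index prime to $\ell$, and all Iwahori subgroups are conjugate. By Sylow's theorem, every pro-$\ell$ subgroup of $G(F_v)$ can therefore be conjugated into any given parahoric subgroup.

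\medskip\noindent
\textbf{(A3) Prasad's formula} \cite[Theorem 3.7 and Proposition 2.10]{Pr}. Let $V$ be admissible and indefinite of dimension $2r+1\geq5$. Let $\Lambda=G(F)\cap\prod_vP_v$, where the $P_v$ are parahoric and their product is compact and open. For a Haar measure that depends only on the signature,
\[
\vol(\Lambda)=D^{\dim G/2}\,\kappa_r^{\,\nu}\prod_ve(P_v).
\]
Here $e(P_v)>1$ for all $v$, and $e(P_v)\geq Nv^{r+1}/(Nv+1)$ if $P_v$ is not hyperspecial.

\medskip\noindent
\textbf{(A4) Shimura curves} \cite[\S11.1]{MR}. Let $B$ be a quaternion algebra split at exactly one real place, and let $\OO$ be a maximal order. The quotient of the hyperbolic plane by $\OO^1$ has area
\[
A=8\pi\,D^{3/2}\zeta_F(2)(4\pi^2)^{-\nu}\prod_v(Nv-1),
\]
where $v$ runs over the finite places at which $B$ ramifies. By the Gauss--Bonnet formula, $d(\OO^1)\leq A/\pi+5$. If $B$ ramifies at no more than one finite place, and that place lies above $2$, it follows that $d(\OO^1)\leq13D^{3/2}$.

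\end{document}
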